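\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\q}{\mathfrak q}
\newcommand{\sol}{\mathrm{solv}}
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mquestion}[mtheorem]{Question}
\newtheorem{mcorollary}[mtheorem]{Corollary}

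\title{Decidability of the solvable Galois group of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Galois group of the maximal solvable extension of any number field has decidable theory in the language of Cherlin, van den Dries and Macintyre. We also show that this theory does not determine the field, although the group itself does. Both results follow from a lifting theorem for solvable embedding problems which controls all the non-cyclic decomposition groups of the solution, together with a global invariant of cohomological degree three.
\end{abstract}

\section{Introduction}

Cherlin, van den Dries and Macintyre \cite{CDM} attached to each profinite group $G$ a many-sorted structure $S(G)$, called its complete system, whose quantifiers range over finite quotients of bounded order. For the absolute Galois group $G_K$ of a field $K$, the sentences about $S(G_K)$ express the solvability of nested finite embedding problems. They are one of the basic tools in the study of decidability of fields.

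Number fields are undecidable by a theorem of J.~Robinson \cite{Ro}, and by the Neukirch--Uchida theorem a number field can be recovered from its absolute Galois group. This leads to the following question.

\begin{mquestion}\label{q1}
Is the theory of $S(G_K)$ decidable for a number field $K$? Does it determine $K$?
\end{mquestion}

A decision procedure would in particular decide every instance of the inverse Galois problem. That problem is solved for solvable groups, by Shafarevich's theorem \cite[Theorem 9.6.1]{NSW}. Moreover, the maximal prosolvable quotient $G_K^{\sol}$ still determines $K$ \cite{Uc}. So it is natural to ask the same about this quotient.

\begin{mquestion}\label{q2}
Is the theory of $S(G_K^{\sol})$ decidable? Does it determine $K$?
\end{mquestion}

This is a first-order counterpart of a problem of Koymans and Pagano \cite{KP}, who asked for a combinatorial description of nilpotent quotients of $G_K$ which would strengthen the nilpotent case of Shafarevich's theorem. By a back-and-forth argument, they found one in nilpotency class 2 for certain imaginary quadratic fields, and they conjectured that some of these fields have isomorphic pronilpotent Galois groups. Shimizu \cite{Sh} recently refuted this conjecture, assuming the weak $p$-adic Schanuel conjecture.

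Much is known about constructing a single extension with prescribed behaviour at finitely many places. Neukirch \cite{Ne} treated solvable groups of order prime to the number of roots of unity in $K$. Harpaz and Wittenberg \cite{HW} proved that the Brauer--Manin obstruction is the only one for supersolvable groups, and Demeio \cite{De} extended this to all solvable groups. Question \ref{q2} requires more. A construction introduces new ramified primes, and the next quantifier can detect their decomposition groups, as well as some invariants which are not local at all.

We answer Question \ref{q2} for all number fields. Question \ref{q1} remains open.

\begin{mtheorem}\label{main1}
There is an algorithm which, given a number field $K$ and a sentence, decides whether this sentence holds in $S(G_K^{\sol})$.
\end{mtheorem}

The isomorphism type of a quotient of bounded order is expressed by a formula. So, relativizing quantifiers, we get the following.

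\begin{mcorollary}
The maximal pro-$p$, pronilpotent and $m$-step solvable quotients of the absolute Galois group of a number field have decidable complete systems.
\end{mcorollary}

\begin{mtheorem}\label{main2}
Let $K$ and $K'$ be finite extensions of a number field $F$, both linearly disjoint from $F(\mu_\infty)$ over $F$. Suppose that $K\otimes_FF_v\cong K'\otimes_FF_v$ as $F_v$-algebras for all places $v$ of $F$. Then $S(G_K^{\sol})\equiv S(G_{K'}^{\sol})$. There are such fields with $K\not\cong K'$.
\end{mtheorem}

The method also yields the following existence statement. The point here is the control of all places outside $S_0$.

\begin{mtheorem}\label{main3}
Let $\Gamma$ be a finite solvable group, $S_0$ a finite set of places of a number field $K$, and $\psi_v\colon G_{K_v}\to\Gamma$ homomorphisms for $v\in S_0$. Suppose that $\sum_{v\in S_0}\inv_v(\psi_v,\mathrm{id})^*c=0$ for every $c\in H^2(\Gamma\times G_K,\mu_\infty)$ which vanishes on $1\times G_K$. Then there is an epimorphism $G_K\to\Gamma$ whose restriction at each $v\in S_0$ is conjugate to $\psi_v$ and whose decomposition groups at all other places are cyclic.
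\end{mtheorem}

To a finite quotient of $G_K$ we attach a {\em state}. It consists of the numbers of places of each local type, as in the Feferman--Vaught theorem, and of a functional on $3$-cocycles. The functional is a version of Kim's arithmetic Chern--Simons invariant \cite{Ki}. Similar fundamental classes are used by Sawin and Wood \cite{SW1,SW2} for $3$-manifolds and for unramified extensions. Our main technical result, Theorem \ref{lift}, says that along a solvable kernel every formal lift of a state comes from a field extension. This reduces each sentence to Presburger arithmetic.

Section 2 lists the facts that we use, and Section 3 introduces states. The lifting theorem is proved in Section 4, and Theorems \ref{main1}, \ref{main2} and \ref{main3} are deduced in Section 5. We finish with two questions.

\section{Preliminaries}

\subsection{Complete systems}

For details, see \cite{CDM} or \cite{Ch}.

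\begin{definition}
Let $G$ be a profinite group. The elements of $S(G)$ are the cosets $gH$ of open normal subgroups $H$, and $gH$ is of sort $k$ if $[G:H]\le k$. There are three relations: inclusion of the underlying subgroups, inclusion of cosets, and the graph of multiplication in each $G/H$.
\end{definition}

An epimorphism $\pi\colon G\to A$ identifies $S(A)$ with a substructure of $S(G)$, via $c\mapsto\pi^{-1}c$.

\subsection{Galois cohomology}

Let $K$ be a number field, $G=G_K$, $n>1$ an integer and $\mu=\bigcup_k\mu_{n^k}$. Coefficient groups, including $\mu$, are written additively. All cochains are continuous and normalized. We write $G_v$ for a decomposition group at $v$. A cochain is {\em unramified} at $v$ if its restriction to $G_v$ is inflated from the quotient by inertia. Every cochain on $G$ is unramified at almost all places. The following is class field theory and Poitou--Tate duality, see \cite[Chapters VII, VIII]{NSW} and \cite[I.4]{Mi}.

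\begin{fact}\label{PT}
Let $p\mid n$ be a prime, $V$ a finite $\F_p[G]$-module, and $V'=\Hom(V,\mu_p)$.
\begin{enumerate}
\item $H^3(G,\mu)=0$, and $\sum_v\inv_v$ vanishes on $H^2(G,\mu)$.
\item A class in $H^2(G_v,V')$ which is orthogonal to $V^{G_v}$ is zero.
\item Let $S$ be a finite set of places containing those above $p\infty$ and those where $V$ is ramified, and let $\T$ be any set of places disjoint from $S$. An element of
$$\bigoplus_{v\in S}H^1(G_v,V)\oplus\bigoplus_{v\in\T}H^1(G_v,V)/H^1_{nr}(G_v,V)$$
comes from a global class unramified outside $S\cup\T$ if and only if it is orthogonal to the finite group of classes in $H^1(G,V')$ unramified outside $S$.
\item The groups of everywhere locally trivial classes in $H^2(G,V)$ and in $H^1(G,V')$ are dual. The pairing of cocycles $e$ and $\xi$ is $\sum_v\inv_v(\beta-y_v\cup\xi)$, where $d\beta=e\cup\xi$ with $\beta\in C^2(G,\mu)$, and $dy_v=e$ on $G_v$.
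\end{enumerate}
\end{fact}

We will also use the standard homotopy for inner automorphisms. Suppose that $d\beta=c$ for a $2$-cochain $\beta$ and that $g$ acts trivially on the coefficients. Write $x'=gxg^{-1}$ and $y'=gyg^{-1}$. Then, up to a coboundary,
\begin{equation}\label{prism}
\beta(x',y')-\beta(x,y)=c(g^{-1},x',y')-c(x,g^{-1},y')+c(x,y,g^{-1}).
\end{equation}

\begin{fact}\label{H3}
Let $V$ be a finite elementary abelian $p$-group. Then $H_3(V)=H_3(V,\Z)$ is generated by the images of $H_3(C)$ for cyclic $C\le V$ and by the Pontryagin products $a\cdot b\cdot c$ for $a,b,c\in V$. If $p=2$, the cyclic subgroups suffice.
\end{fact}
{\em Proof.} The dual group $H^4(V,\Z)$ is the image of the Bockstein map on $H^3(V,\F_p)$. For odd $p$ it is $S^2V^*\oplus\Lambda^3V^*$. The first summand is detected by cyclic subgroups. The second vanishes on them and is detected by products. For $p=2$ it is spanned by the polynomials $x_i^4$, $x_i^2x_j^2$ and $x_ix_jx_k(x_i+x_j+x_k)$, $i<j<k$, and these are linearly independent as functions on $V$. \eop

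\section{States}

Fix a number field $K$, a perfect square $n>1$ and a power $N\ge n$ of $n$. Put
$$U=\Gal(K(\mu_{nN})/K)\subseteq(\Z/nN)^*.$$
A {\em level} is an integer $M$ with $n\mid M\mid N$. Fix an embedding of abstract groups $\log\colon\mu\to\Q/\Z$.

A {\em $U$-group} is a finite group with an epimorphism onto $U$ whose kernel has exponent dividing $n$. Homomorphisms between groups equipped with maps to $U$ are always assumed to commute with these maps.

We now fix finite groups $T$ which model the local Galois groups, together with homomorphisms $\theta\colon C^2(T,\mu_N)\to\Q/\Z$. Call a place {\em bad} if it divides $n\infty$, and {\em good} otherwise.

For bad $v$, let $T_v$ be a finite quotient of $G_{K_v}$ through which the map to $U$ factors. Let $\theta$ be any homomorphism which agrees with $\inv_v$ on cocycles.

For $q\in U$ of order $o(q)$, let
$$T_q=\langle\sigma,\tau\mid \tau^n=\sigma^{n\,o(q)}=1,\ \sigma\tau\sigma^{-1}=\tau^q\rangle,$$
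mapped to $U$ by $\sigma\mapsto q$ and $\tau\mapsto1$. In an extension of $T_q$ by $\mu_N$, the element $r=\tilde\sigma\tilde\tau\tilde\sigma^{-1}\tilde\tau^{-q}\in\mu_N$ does not depend on the lifts $\tilde\sigma,\tilde\tau$. It is additive in the extension class and vanishes on classes inflated from $T_q/\langle\tau\rangle$. So we can choose $\theta$ equal to $\log r$ on cocycles and to zero on all cochains inflated from $T_q/\langle\tau\rangle$. Note that $T_1=(\Z/n)^2$, and
\begin{equation}\label{comm}
\theta(b)=\log\bigl(b(\sigma,\tau)-b(\tau,\sigma)\bigr)\quad\text{for }b\in Z^2(T_1,\mu_N).
\end{equation}
For good $v$ we put $T_v=T_q$, where $q$ is the norm of $v$ modulo $nN$.

\begin{definition}
A marking at $v$ consists of a decomposition group $G_v$, an epimorphism $h_v\colon G_v\to T_v$ (the given one if $v$ is bad), and a homomorphism $\varphi_v\colon C^2(G_v,\mu)\to\Q/\Z$ such that $\varphi_v=\inv_v$ on cocycles and $\varphi_v\circ h_v^*=\theta$. It is standard if $v$ is good, $h_v$ sends a Frobenius element to $\sigma$ and the inertia group onto $\langle\tau\rangle$, and $\varphi_v$ vanishes on unramified cochains.
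\end{definition}

\begin{lemma}\label{markings}
If $\inv_v\circ h_v^*=\theta$ on cocycles, then $h_v$ is part of a marking. Every decomposition group at a good place has a standard marking.
\end{lemma}
{\em Proof.} The first statement holds because $h_v^*$ is injective on cochains and $\Q/\Z$ is divisible.

Let $v$ be good. The usual presentation of the tame Galois group gives an epimorphism $h_v$ with the required behaviour on Frobenius and inertia. It also shows that an extension of $T_v$ by $\mu_N$ splits over $G_v$ if and only if $r=0$. Thus $\inv_v\circ h_v^*$ and $\log r$ have the same kernel, so they differ by a unit factor. The automorphism $\tau\mapsto\tau^k$ multiplies $r$ by $k$, so we can make them equal.

It remains to check that the three requirements on $\varphi_v$ are consistent. Suppose $a+h_v^*b+w=0$, where $a$ is a cocycle and $w$ is unramified. Then $db$ is inflated from $T_v/\langle\tau\rangle\cong\langle\sigma\rangle$. Hence $db=db_0$, where $b_0$ is the inflation of $b|_{\langle\sigma\rangle}$. The unramified cocycle $w+h_v^*b_0$ has invariant zero, and so $\inv_v(a)=-\theta(b-b_0)=-\theta(b)$. \eop

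For good $v$, every homomorphism from $G_v$ to a $U$-group is tame and factors through $h_v$, whatever the marking. Indeed, this is clear for a standard $h_v$, and all epimorphisms $G_v\to T_v$ over $U$ have the same kernel.

\begin{definition}
Let $A$ be a $U$-group. A type of $A$ is a homomorphism $f\colon T_v\to A$ with $v$ bad, or $f\colon T_q\to A$ with $q\in U$; the label $v$ or $q$ is part of the type. A type is counted unless it is of the second kind and $f(\tau)=1$. A state of $A$ of level $M$ is a pair $(m,z)$, where $m$ assigns a natural number to each counted type, $z\colon Z^3(A,\mu_M)\to\Q/\Z$ is a homomorphism, and
\begin{equation}\label{state}
z(db)=\sum_f m(f)\,\theta(f^*b)\quad\text{for all }b\in C^2(A,\mu_M).
\end{equation}
\end{definition}

A state can be restricted to a lower level. It can also be pushed forward along a homomorphism $\alpha$ of $U$-groups: one replaces $z$ by $z\circ\alpha^*$ and each type $f$ by $\alpha f$, and one discards the types which are no longer counted. This preserves (\ref{state}), since $\theta\circ f^*=0$ when $f$ is not counted.

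A {\em marked epimorphism} is an epimorphism $\pi\colon G\to A$ onto a $U$-group together with markings at all places, almost all of them standard, such that $\pi|_{G_v}=f_vh_v$ for some types $f_v$. Let $m_\pi(f)$ be the number of $v$ with $f_v=f$. For $c\in Z^3(A,\mu_N)$, choose $\beta\in C^2(G,\mu)$ with $d\beta=\pi^*c$, and put
$$z_\pi(c)=\sum_v\varphi_v(\beta|_{G_v}).$$
The sum is finite. By Fact \ref{PT}(1), $\beta$ exists and the sum does not depend on it. Taking $\beta=\pi^*b$ for $c=db$, we see that $(m_\pi,z_\pi)$ is a state. We call it, and also its restriction to any level, the {\em state of $\pi$}. Its formation commutes with pushforward along epimorphisms.

\section{Lifting states}

The aim of this section is the following theorem.

\begin{theorem}\label{lift}
There is a computable function $R$ with the following property. Let $\alpha\colon B\to A$ be an epimorphism of $U$-groups whose kernel is solvable of order at most $k$, and let $M$ and $M'=n^{R(k)}M$ be levels. Let $\pi\colon G\to A$ be a marked epimorphism, and let $(m,z)$ be a state of $B$ of level $M'$ whose pushforward is the state of $\pi$. Then there is a marked epimorphism $\rho\colon G\to B$ with $\alpha\rho=\pi$ whose state agrees with $(m,z)$ at level $M$.
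\end{theorem}

We begin with a lemma which produces classes with small decomposition groups. Its pigeonhole proof is essentially the one used for Shafarevich's theorem in \cite[Section 9.5]{NSW}, and it goes back to Shafarevich and Neukirch. We include it because we need a slightly more precise statement.

Let $E/K$ be a finite Galois extension with group $A$ and with $\mu_p\subseteq E$. Let $S$ be a finite set of places containing those above $p\infty$ and those ramified in $E$. Let $\T$ be the set of places outside $S$ which split completely in $E$. For a finite $\F_p[A]$-module $V$, put $P=\Map(A,V)$, with $(af)(\gamma)=af(a^{-1}\gamma)$, and let $\tr\colon P\to V$ be the sum of the values.

\begin{lemma}\label{blank}
Let $\Sigma\subseteq\T$ be finite, and let $\Omega\supseteq E$ be finite and Galois over $K$ and unramified outside $S\cup\Sigma$. Let $\chi_\lambda\in H^1(G_\lambda,P)$, $\lambda\in\Sigma$, be a family of unramified classes which is orthogonal to $H^1(\Gal(\Omega/K),P')$. Then there is $\chi\in H^1(G,P)$ such that:
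\begin{enumerate}
\item $\chi$ is trivial at all $v\in S$ and equal to $\chi_\lambda$ at all $\lambda\in\Sigma$;
\item each $\lambda$ at which $\chi$ is ramified splits completely in $\Omega$, and $|\chi(G_\lambda)|=p$.
\end{enumerate}
If all $\chi_\lambda$ are zero and generators $\tau_\lambda$ of the tame inertia groups are given, we can also arrange that $\tr\chi(\tau_\lambda)$ is a prescribed element of $V$ for some $\lambda\in\T$.
\end{lemma}
{\em Proof.} By Shapiro's lemma, we are looking for a homomorphism $G_E\to V$. We first treat one coordinate, using Kummer theory. So we are given local unit classes at the primes of $E$ above $\Sigma$, and trivial classes above $S$, which together are orthogonal to $\Hom(\Gal(\Omega/E),\F_p)$. We will find $a\in E^*$ with these local classes modulo $p$-th powers such that the primes $\q$ with $p\nmid v_\q(a)$ have the following properties. There is at least one of them, they lie over distinct places of $K$ which split completely in $\Omega$, and $a$ is a $p$-th power at $\gamma\q$ for all $\gamma\in A\setminus\{1\}$.

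Put $d=2$ if $p$ is odd, and $d=3$ if $p=2$. We construct elements $a_1,a_2,\ldots$ of $E^*$ and primes $\q_1,\q_2,\ldots$ lying over distinct places outside $S\cup\Sigma$ which split completely in $\Omega$. The divisor of $a_j$ will be $\q_j$ modulo $p$, and $a_j^d$ will have the given local classes.

At step $j$ we may also prescribe the power residue symbols $(a_j/\gamma\q_i)$ for all $i<j$ and $\gamma\in A$. Indeed, by class field theory, the existence of $a_j$ is a condition on the Frobenius of $\q_j$ in the maximal abelian extension of $E$ of exponent $p$ unramified outside the primes above $S\cup\Sigma$ and the $\gamma\q_i$. By orthogonality, the required Frobenius is trivial on the intersection of this field with $\Omega$. So Chebotarev's theorem provides $\q_j$.

Put $\omega_i(\gamma)=(a_i/\gamma\q_i)$ for $\gamma\ne1$. Hilbert reciprocity for $a_i$ and $\gamma a_j$ gives
$$(a_i/\gamma\q_j)=\gamma\,(a_j/\gamma^{-1}\q_i)\quad\text{whenever }\q_i\ne\gamma\q_j.$$
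In particular, $\omega_i(\gamma)=\gamma\omega_i(\gamma^{-1})$.

If $p$ is odd, prescribe $(a_j/\gamma\q_i)=-\omega_i(\gamma)$ for $\gamma\neq1$. There are $i<j$ with $\omega_i=\omega_j$, and then $a=a_ia_j$ is as required.

Let $p=2$. We claim that $\omega_i(\gamma)=0$ for each involution $\gamma$. Induce the quadratic character of $a_i$ to a real representation over the fixed field of $\gamma$, and consider its second Stiefel--Whitney class. Above $S$, the representation is locally the sum of the trivial character and another character, so the local invariant is zero. At all other places except the one below $\q_i$, the representation is unramified. At that place the invariant is $(a_i,\gamma a_i)_{\q_i}=\omega_i(\gamma)$. The claim follows by reciprocity.

Hence $\omega_i=\omega_i^++\omega_i^-$, where $\omega_i^-(\gamma)=\omega_i^+(\gamma^{-1})$ and $\omega_i^+$ depends only on $\omega_i$. Prescribe $(a_j/\gamma\q_i)=\omega_i^+(\gamma)$ if there is no $l$ with $i<l<j$ and $\omega_l=\omega_i$, and $(a_j/\gamma\q_i)=\omega_i^-(\gamma)$ otherwise. Let $i<j<l$ be three consecutive occurrences of one function $\omega$, and put $a=a_ia_ja_l$. At each of $\gamma\q_i$, $\gamma\q_j$ and $\gamma\q_l$, the symbol of $a$ is $(\omega+\omega^++\omega^-)(\gamma)=0$.

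Now treat the coordinates of $V$ one after another. After each of them, adjoin to $\Omega$ the $p$-th roots of the conjugates of $a$, and add the new ramified places to $\Sigma$, with zero local data. The group $\Gal(\Omega/E)$ acquires a direct factor $\F_p^A$ whose characters are unramified above the original $\Sigma$. So orthogonality is preserved, and the sum of the resulting classes satisfies (1) and (2).

For the last statement, use a single character multiplied by a vector $v\in V$. At a given ramified place, $\tr\chi(\tau_\lambda)$ is a fixed non-zero multiple of $\gamma v$ for a fixed $\gamma$, so we can choose $v$ accordingly. \eop

If $V$ is a subgroup of $\ker(B\to U)$, then each $\varepsilon\in H_3(V)$ defines, via $\log$, a functional on $Z^3(B,\mu_M)$ which kills coboundaries. We denote it by $\varepsilon$ as well. Most of the work is contained in the next proposition.

\begin{proposition}\label{weak}
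Let $\alpha\colon B\to A$ be an epimorphism of $U$-groups whose kernel $V\neq0$ is an elementary abelian $p$-group, and let $M$ and $p^2M$ be levels. Let $\pi\colon G\to A$ be a marked epimorphism, and let $(m,z)$ be a state of $B$ of level $p^2M$ whose pushforward is the state of $\pi$. Then there is a marked epimorphism $\rho\colon G\to B$ with $\alpha\rho=\pi$ whose state at level $M$ is $(m,z+\varepsilon)$, where $\varepsilon\in H_3(V)$ is a sum of products $a\cdot b\cdot c$. If $p=2$, one can take $\varepsilon=0$.
\end{proposition}
{\em Proof.} Let $E$ be the fixed field of $\ker\pi$. Choose a section $\varsigma\colon A\to B$ with $\varsigma(1)=1$, and define $y\colon B\to V$ by $b=y(b)\varsigma(\alpha b)$. Then $dy=\alpha^*e$ for some $e\in Z^2(A,V)$. We often omit $\pi^*$ and $\alpha^*$ from the notation.

We first lift each type $f_v$ of $\pi$ to a type $f'_v$ of $B$, so that each counted type $f'$ occurs exactly $m(f')$ times. If $\alpha f'$ is counted, the hypothesis on $m$ provides exactly the places needed. If it is not, Chebotarev's theorem provides infinitely many decomposition groups at which $\pi$, with a standard marking, has type $\alpha f'$. Passing to these markings does not affect $z_\pi$, as long as the old markings there were standard and the finitely many cochains $\beta$ which define $z_\pi$ are unramified there. At the remaining places we choose lifts which are not counted.

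Put $\rho_v=f'_vh_v$. Let $S$ be the finite set of places at which $f'_v$ is counted or the marking is not standard, and let $\T$ be as in Lemma \ref{blank}. For $\lambda\in\T$ we have $T_\lambda=T_1$, and we choose a Frobenius element $\sigma_\lambda$ and a generator $\tau_\lambda$ of tame inertia lifting $\sigma$ and $\tau$.

We will have to conjugate the decomposition groups at $S$. To keep track of this, let $\G$ be the free profinite product of $G$ and the free profinite group on letters $g_v$, $v\in S$. These letters are killed by $\pi$ and act trivially on all modules. Put $D_v=g_vG_vg_v^{-1}$ for $v\in S$, with the transported marking, and $D_v=G_v$ for $v\notin S$. Restriction from $\G$ to $G$ is an isomorphism on cohomology in degrees at least $2$ \cite[Section 4.1]{NSW}. So for $c\in Z^3(\G,\mu)$ we can define
$$Z(c)=\sum_v\varphi_v(\beta|_{D_v}),\quad\text{where }d\beta=c.$$
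Using the retraction $g_v\mapsto1$, we see that $Z\circ\pi^*=z_\pi$.

By a {\em solution} we mean a lift $\rho\colon\G\to B$ of $\pi$ which equals $f'_vh_v$ on $D_v$ for $v\in S$, which is unramified outside $S\cup\T$, and for which every non-zero element of $V$ is of the form $\rho(\tau_\lambda)$ with $\lambda\in\T$. Put $z_\rho=Z\circ\rho^*$. By (\ref{state}),
\begin{equation}\label{defect}
(z_\rho-z)(db)=\sum_{\lambda\in\T}\varphi_\lambda(\rho^*b)\quad\text{for }b\in C^2(B,\mu_{p^2M}).
\end{equation}
Call a cochain on $\G$ {\em admissible} if it vanishes on $D_v$ for all $v\in S$ and is unramified outside $S\cup\T$. A cocycle $x$ on $G$ with $x|_{G_v}=da_v$ for $v\in S$ extends to a cocycle on $\G$ vanishing on these $D_v$, by putting $x(g_v)=a_v$. For $x\in Z^1(\G,V)$, we write $x\rho$ for the lift $g\mapsto x(g)\rho(g)$.

\medskip\noindent
{\bf Part 1.} {\em There is a solution.}

\smallskip\noindent
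{\em Proof.} Choose distinct places $\lambda_w\in\T$ for $w\in V\setminus\{0\}$, and redefine $\rho_{\lambda_w}$ by $\sigma\mapsto0$, $\tau\mapsto w$. Put $y_v=\rho_v^*y$. Let $\xi\in Z^1(A,V')$ and $d\beta=e\cup\xi$ on $G$. On $B$ we have $e\cup\xi=d(y\cup\xi)$, and $y\cup\xi$ vanishes on $V$. So (\ref{state}) gives
$$\sum_v\varphi_v(\beta)=z_\pi(e\cup\xi)=z(d(y\cup\xi))=\sum_v\varphi_v(y_v\cup\xi),$$
that is, $\sum_v\inv_v(\beta-y_v\cup\xi)=0$.

By Chebotarev's theorem, a class in $H^1(G,V')$ which is trivial at almost all $\lambda\in\T$ comes from $A$. Hence Fact \ref{PT}(4) shows that $\pi^*e$ is a coboundary, so $\pi$ has a lift $\rho_0\colon G\to B$. Taking $\beta=\rho_0^*y\cup\xi$, we see that the family of local cocycles $x_v=y_v-\rho_0^*y$ is orthogonal to $H^1(A,V')$.

Let $S'$ consist of $S$, the $\lambda_w$ and the places where $\rho_0$ is ramified. By Fact \ref{PT}(3), there is a cocycle $x$, unramified outside $S'\cup\T$, which is cohomologous to $x_v$ at each $v\in S'$. At these places $x\rho_0$ is conjugate to $\rho_v$ by an element of $V$. Choosing the images of the $g_v$ accordingly, we get a solution. \eop

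We now describe the cocycles on $B$ which become trivial on $V$. For $l\mid N$, put $I_l=\Map(A,\mu_l)$ and $Q_l=I_l/\mu_l$. For a cochain $k$ with values in $Q_l$, let $\hat k$ be its lift whose values vanish at $1\in A$. If $k$ is a $2$-cocycle on $B$ or on $\G$, then $\partial k=d\hat k$ is a $\mu_l$-valued $3$-cocycle which vanishes on the kernel of the map to $A$. By Shapiro's lemma, on $B$ these cocycles represent exactly the kernel of $H^3(B,\mu_l)\to H^3(V,\mu_l)$.

If $k=dk_1$, then $\partial k=db$ for the $\mu_l$-valued cochain $b=\hat k-d\hat k_1$, which vanishes on the kernel of the map to $A$. This has two consequences. First, $\Phi=Z\circ\partial$ kills the coboundaries of admissible cochains. Second, by (\ref{defect}), for each solution $\rho$ the formula
$$\delta_\rho(k)=(z_\rho-z)(\partial k)=\Phi(\rho^*k)-z(\partial k)$$
defines a functional on $H^2(B,Q_l)$ for $l\mid p^2M$. It kills the classes inflated from $A$. Our goal in Parts 2--4 is to make it vanish on $\mathcal H=H^2(B,Q_{pM})$.

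For $k\in\mathcal H$, the commutator pairing $[v,w]=k(v,w)-k(w,v)$ on $V$ is alternating and $A$-equivariant. Let $\kappa_k(\gamma)(v,w)\in\mu_p$ be the value of $\widehat{[v,w]}$ at $\gamma\in A$. Equivariance says that $\kappa_k$ is a $1$-cocycle on $A$ with values in the module of alternating forms $V\times V\to\mu_p$. Put $\mathcal H_0=\{k\in\mathcal H:\kappa_k=0\}$.

Every alternating form $b$ is the commutator pairing of a class in $H^2(V,\mu_p)=H^2(B,I_p)$. Let $k_b$ be the image of such a class in $\mathcal H$. By (\ref{comm}) and (\ref{defect}),
\begin{equation}\label{kb}
\kappa_{k_b}(\gamma)=\gamma b-b,\qquad
\delta_\rho(k_b)=-\sum_{\lambda\in\T}\log b(\rho(\sigma_\lambda),\rho(\tau_\lambda)).
\end{equation}

Let $\X$ be the group of admissible cocycles in $Z^1(\G,P)$.

\medskip\noindent
{\bf Part 2.} {\em There is a solution $\rho$ with $\delta_\rho=0$ on $\mathcal H_0$. Replacing $\rho$ by $(\tr\chi)\rho$, for $\chi\in\X$, does not change $\delta_\rho$ on $\mathcal H_0$.}

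\smallskip\noindent
{\em Proof.} Let $k\in\mathcal H_0$, and consider the corresponding extension of $B$ by $Q=Q_{p^2M}$. The preimage of $V$ is abelian, and it has an additive section $j$, because $Q_{pM}\subseteq pQ$. Put $\eta(a)=aja^{-1}-j$, so that $\eta\in Z^1(A,\Hom(V,Q))$. Computing the cocycle of the extension from $j$ and a lift of $\varsigma$, we get a representative of $k$ of the form
$$\eta\cup y+\alpha^*\epsilon,\qquad\epsilon\in C^2(A,Q).$$
For such a cocycle and an admissible $x\in Z^1(\G,V)$, we have $\delta_{x\rho}-\delta_\rho=\Phi(\eta\cup x)$. Since $\Hom(P,Q)$ is induced, $\eta\circ\tr=d\eta_0$ for some $\eta_0$. So $\eta\cup\tr\chi=d(\eta_0\cup\chi)$, and the second statement follows.

Fix a solution $\rho$ and a finite set $\Sigma_0\subseteq\T$ on which $\rho(\tau_\lambda)$ takes all non-zero values. Let $x$ range over the admissible cocycles which vanish at $\Sigma_0$. Then each $x\rho$ is a solution. By duality of finite abelian groups, it is enough to show that if $\Phi(\eta\cup x)=0$ for all such $x$, then $\eta$ is a coboundary. Indeed, in that case $\eta\cup y+\alpha^*\epsilon$ is cohomologous to an inflated cocycle, so it is killed by $\delta_\rho$.

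Put $u=d\hat\eta\in Z^2(A,V')$. Since $\Hom(V,I_{p^2M})$ is induced, it suffices to show that $u$ is a coboundary. We have $\partial(\eta\cup x)=u\cup x$. Let $d\beta=u\cup x$ and $a_v=x(g_v)$. By (\ref{prism}), our assumption reads
$$\sum_{v\in S}\inv_v(\beta|_{G_v}-u\cup a_v)+\sum_{v\notin S}\varphi_v(\beta|_{G_v})=0.$$
Take $x|_G=0$ and arbitrary $a_v\in V^{G_v}$. By Fact \ref{PT}(2), we get $u=dw_v$ on $G_v$ for $v\in S$. The same holds for $v\notin S$, with $w_v$ unramified and with $w_v=0$ for $v\in\T$. The equation becomes $\sum_v\inv_v(\beta-w_v\cup x)=0$. Applying it to the everywhere locally trivial $x$ and using Fact \ref{PT}(4), we get $u=dw$ on $G$.

Let $S'$ consist of $S$, $\Sigma_0$ and the places where $w$ is ramified. For $x$ locally trivial at $S'$, we take $\beta=w\cup x$ and obtain $\sum_{\lambda\in\T\setminus S'}\inv_\lambda(w\cup x)=0$. By Fact \ref{PT}(3), there is $\xi\in Z^1(G,V')$ which agrees with $w$ on $G_\lambda$ for all $\lambda\in\T\setminus S'$. On $G_E$, the cochain $w-\xi$ is a $G$-equivariant homomorphism, so it is zero by Chebotarev's theorem. Thus $w-\xi$ is inflated from $A$, and $u$ is a coboundary on $A$. \eop

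The next two parts use the same piece of linear algebra. Let $\Sigma\subseteq\T$ be finite, and let $t_\lambda$, $\lambda\in\Sigma$, be vectors which take all non-zero values in $V$. To a family $(f_\lambda)\in P^\Sigma$ we attach the elements
\begin{equation}\label{lin}
\sum_{\lambda,\gamma}(\gamma b)(f_\lambda(\gamma),t_\lambda)\in\mu_p
\qquad\text{and}\qquad \tr f_\lambda\in V/\langle t_\lambda\rangle,
\end{equation}
where $b$ ranges over all bilinear forms $V\times V\to\mu_p$. Suppose that $\Gal(\Omega/E)=V$ and that $\tau_\lambda$ maps to $t_\lambda$. By Shapiro's lemma and (\ref{comm}), the vanishing of the sums in (\ref{lin}) is the orthogonality condition of Lemma \ref{blank} for the unramified classes $\sigma_\lambda\mapsto f_\lambda$.

A linear combination of the expressions (\ref{lin}) is given by a form $b$ and by elements $\ell_\lambda\in V'$ with $\ell_\lambda(t_\lambda)=0$.

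\begin{claim}\label{la}
Let $\kappa(\gamma)$, $\gamma\in A$, be bilinear forms with $\kappa(1)=0$. Suppose that
$$\sum_{\lambda,\gamma}\kappa(\gamma)(f_\lambda(\gamma),t_\lambda)
=\sum_{\lambda,\gamma}(\gamma b)(f_\lambda(\gamma),t_\lambda)-\sum_\lambda\ell_\lambda(\tr f_\lambda)$$
for all $(f_\lambda)$. Then $\ell_\lambda=b(\cdot,t_\lambda)$, the form $b$ is alternating, and $\kappa(\gamma)=\gamma b-b$.
\end{claim}
{\em Proof.} Comparing coefficients gives $\kappa(\gamma)(\cdot,t_\lambda)=(\gamma b)(\cdot,t_\lambda)-\ell_\lambda$. For $\gamma=1$ we get $\ell_\lambda=b(\cdot,t_\lambda)$, so $b(t_\lambda,t_\lambda)=0$. The $t_\lambda$ exhaust $V\setminus\{0\}$, so the claim follows. \eop

Call a solution {\em cyclic} if $\rho(G_\lambda)$ is cyclic for all $\lambda\in\T$.

\medskip\noindent
{\bf Part 3.} {\em There is a cyclic solution $\rho$ with $\delta_\rho=0$ on $\mathcal H_0$.}

\smallskip\noindent
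{\em Proof.} Take $\rho$ from Part 2. Let $\Omega$ be the field cut out by $\rho|_G$, and let $\Sigma$ be the set of places of $\T$ ramified in it. Put $s_\lambda=\rho(\sigma_\lambda)$ and $t_\lambda=\rho(\tau_\lambda)$. We look for $(f_\lambda)$ such that the sums in (\ref{lin}) vanish and $s_\lambda+\tr f_\lambda\in\langle t_\lambda\rangle$.

By Claim \ref{la} with $\kappa=0$, this linear system is solvable if $\sum_\lambda b(s_\lambda,t_\lambda)=0$ for every invariant alternating form $b$. For such $b$ we have $k_b\in\mathcal H_0$, so this holds by (\ref{kb}). Lemma \ref{blank} now gives $\chi\in\X$ such that $(\tr\chi)\rho$ is a cyclic solution. \eop

\noindent
{\bf Part 4.} {\em There is a cyclic solution $\rho$ with $\delta_\rho=0$ on $\mathcal H$.}

\smallskip\noindent
{\em Proof.} Take $\rho$ from Part 3. For $\chi\in\X$, put $\Delta(\chi)=\delta_{(\tr\chi)\rho}-\delta_\rho$. This is a functional on $\mathcal H$.

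\begin{claim}\label{quad}
For $\chi,\chi'\in\X$, $x'=\tr\chi'$ and $k\in\mathcal H$,
$$\bigl(\Delta(\chi+\chi')-\Delta(\chi)-\Delta(\chi')\bigr)(k)
=\sum_{\lambda\in\T}\sum_{\gamma\in A}\inv_\lambda\bigl(\kappa_k(\gamma)(\chi_\gamma\cup x')\bigr),$$
where $\chi_\gamma(g)=\chi(g)(\gamma)$.
\end{claim}
{\em Proof.} The first step is Zarhin's computation \cite{Za}. Let $\mathcal E$ be the extension of $B$ by $Q_{pM}$ defined by $k$. For a map $W\colon\G\to\mathcal E$ lifting a homomorphism to $B$, put $o(W)(g,h)=W(g)W(h)W(gh)^{-1}$. Lift $\rho$, $x=\tr\chi$ and $x'$ to maps $W$, $Y$ and $Y'$, using the normalized section which gives $k$. The preimage of $V$ in $\mathcal E$ centralizes $Q_{pM}$. So commuting $Y(g)$ past $W(g)Y'(h)W(g)^{-1}$ gives
$$o(Y'YW)-o(YW)-o(Y'W)+o(W)=[x\cup x'],$$
where $[x\cup x'](g,h)=[x(g),gx'(h)]$. The four terms on the left are the pullbacks of $k$ under $(x+x')\rho$, $x\rho$, $x'\rho$ and $\rho$, up to coboundaries of admissible cochains. So the left-hand side of the claim is $\Phi([x\cup x'])$.

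Since $\kappa=\kappa_k$ is a cocycle, the pairing $P\times V\to I_p$ which sends $(f,t)$ to the function $a\mapsto\sum_\gamma(\kappa(a)-\kappa(\gamma))(f(\gamma),t)$ is equivariant. So it turns $\chi\cup x'$ into a cocycle. This cocycle is $\widehat{[x\cup x']}-\beta$, where $\beta=\sum_\gamma\kappa(\gamma)(\chi_\gamma\cup x')$. Hence $\partial[x\cup x']=d\beta$. As $\beta$ is admissible, the claim follows. \eop

Let $\Omega$ range over the finite Galois extensions of $K$ which are unramified outside $S\cup\T$ and contain the field cut out by $\rho|_G$. Call $\chi\in\X$ {\em $\Omega$-small} if the following hold for all $\lambda\in\T$:
\begin{itemize}
\item if $\lambda$ is ramified in $\Omega$, then $\chi|_{G_\lambda}=0$;
\item if $\chi$ is ramified at $\lambda$, then $\lambda$ splits completely in $\Omega$;
\item $\tr\chi(G_\lambda)$ is cyclic.
\end{itemize}
For such $\chi$, the lift $(\tr\chi)\rho$ is again a cyclic solution.

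The finite set of values of $\Delta$ on $\Omega$-small cocycles decreases as $\Omega$ grows. So it is a constant set $\mathcal D$ for all $\Omega$ containing some $\Omega_1$. Suppose that $\chi$ is $\Omega_1$-small and that $\chi'$ is small for the compositum of $\Omega_1$ and the field cut out by $\chi$. Then $\chi+\chi'$ is $\Omega_1$-small, and $\Delta(\chi+\chi')=\Delta(\chi)+\Delta(\chi')$ by Claim \ref{quad}. Thus $\mathcal D$ is a group. It remains to prove that $\delta_\rho\in\mathcal D$, that is, that $\delta_\rho(k)=0$ for every $k$ killed by $\mathcal D$.

Adding up cocycles from the last statement of Lemma \ref{blank} in the same way, we obtain an $\Omega_1$-small $\chi'$ such that $t_\lambda=x'(\tau_\lambda)$, where $x'=\tr\chi'$, takes all non-zero values in $V$. Let $\Sigma=\{\lambda\in\T:t_\lambda\ne0\}$, and let $\Omega$ be the compositum of $\Omega_1$ and the field cut out by $x'$. Then $\Gal(\Omega/E)=\Gal(\Omega_1/E)\times V$, and the characters of the first factor are trivial at $\Sigma$.

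Let $(f_\lambda)\in P^\Sigma$ be any family for which all the expressions (\ref{lin}) vanish. Apply Lemma \ref{blank} to $\Omega$, with these data at $\Sigma$ and zero data at the places of $\T$ ramified in $\Omega_1$. We get $\chi\in\X$ such that both $\chi$ and $\chi+\chi'$ are $\Omega_1$-small. Since $k$ is killed by $\mathcal D$, Claim \ref{quad} and (\ref{comm}) give
$$\sum_{\lambda\in\Sigma}\sum_{\gamma\in A}\kappa_k(\gamma)(f_\lambda(\gamma),t_\lambda)=0.$$
So this linear function of $(f_\lambda)$ is a combination of the expressions (\ref{lin}). By Claim \ref{la}, $\kappa_k(\gamma)=\gamma b-b$ for an alternating form $b$. By (\ref{kb}), $k-k_b\in\mathcal H_0$, and $\delta_\rho(k_b)=0$ because $\rho$ is cyclic. Hence $\delta_\rho(k)=0$. \eop

\noindent
{\bf Part 5.} {\em The markings can be chosen as required.}

\smallskip\noindent
{\em Proof.} Take $\rho$ from Part 4. At each ramified $\lambda\in\T$, compose $h_\lambda$ with an element of $\mathrm{SL}_2(\Z/n)$ so that the type of $\rho$ kills $\tau$. By (\ref{comm}) and Lemma \ref{markings}, the new map is part of a marking. This does not affect $\Phi$, whose definition applies $\varphi_\lambda$ only to cocycles.

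Now the counted types of $\rho$ are given by $m$, and $z_\rho-z$ kills coboundaries. At level $pM$ it also kills all classes which are trivial on $V$. Since $H^2(V,\mu)$ is killed by $p$, a class in $H^3(V,\mu_M)$ which dies in $H^3(V,\mu)$ dies already in $H^3(V,\mu_{pM})$. So at level $M$ we have $z_\rho=z+\varepsilon$ for some $\varepsilon\in H_3(V)$.

By Fact \ref{H3}, it is enough to show that $\varepsilon$ can be changed by any element of $H_3(C)$, for any $C\le V$ of order $p$. Choose a ramified $\lambda\in\T$ with $\rho(G_\lambda)=C$. For $j\in\Z$, let $h_j$ be the composition of $h_\lambda$ with the automorphism $\sigma\mapsto\sigma$, $\tau\mapsto\sigma^{pj}\tau$, and extend it to a marking $(h_j,\varphi_j)$. The type of $\rho$ stays the same, and the change in $z_\rho(c)$ depends only on the class of $c$ in $H^3(C,\mu_M)\cong\Z/p$.

Let $x_0,x_1\colon T_1\to\F_p$ be the two lowest $p$-adic digits of the exponent of $\sigma$; here we use $p^2\mid n$. Let $x'$ be the exponent of $\tau$ modulo $p$, and let $\zeta$ generate $\mu_p$. For $b=(x_0\cup x_1)\zeta$, the cocycle $db$ is inflated from a generator of $H^3(C,\mu_M)$, and $\theta(b)=0$. Moreover, $h_j^*b-h_\lambda^*b=j\,h_\lambda^*(x_0\cup x')\zeta$. Therefore
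$$\varphi_j(h_\lambda^*b)-\varphi_\lambda(h_\lambda^*b)=-j\log\zeta,$$
and all $p$ possible changes occur.

Finally, we return from $\G$ to $G$. For $v\in S$, choose $g'_v$ in an inertia group at a place of $\T$ with $\rho(g'_v)=\rho(g_v)$. It acts trivially on $\mu$. The map $\rho$ factors through the retraction $\G\to G$ given by $g_v\mapsto g'_v$. So the epimorphism $\rho|_G$, with the markings at $v\in S$ transported to $g'_vG_v(g'_v)^{-1}$, has state $(m,z_\rho)$. This completes the proof of Part 5 and of the proposition. \eop

\noindent
{\em Proof of Theorem \ref{lift}.} The kernel has a series of subgroups, normal in $B$, with elementary abelian factors. We push $(m,z)$ forward to the corresponding quotients and lift one step at a time. So we can assume that the kernel $V$ is an elementary abelian $p$-group. Proposition \ref{weak} gives $\rho_0$ with state $(m,z+\varepsilon)$. If $p=2$, we are done.

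Let $p$ be odd, and write $-\varepsilon/4=\sum_ia_i\cdot b_i\cdot c_i$. Let $\nu\in H_3(V^3)$ be the sum of the same products with $a_i$, $b_i$ and $c_i$ placed in the first, second and third copy of $V$, respectively. Put $J=3(3|H_3(V)|^3+1)$, and $B_j=V^j\rtimes B$ for $j\le J$. These groups are fibre powers of $B$ over $A$, so they are $U$-groups.

We construct marked epimorphisms $\rho_j\colon G\to B_j$ inductively. Push the state of $\rho_{j-1}$ forward along the inclusion $B_{j-1}\to B_j$. If $3\mid j$, add the class $\nu$ on the last three copies of $V$; it projects to zero in $B_{j-1}$. Then apply Proposition \ref{weak} to $B_j\to B_{j-1}$. This introduces an error $\varepsilon_j$, which is a sum of products in the $j$-th copy of $V$.

The copies of $V$ form $J/3$ consecutive triples, and four of these triples have the same triple of errors. Give their members the coefficients
$$(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1),$$
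and give all other copies the coefficient $0$. Denote the coefficients by $e_j$. Define the homomorphism $\psi\colon B_J\to B$ by $\psi((v_j),b)=(\sum e_jv_j)b$, and put $\rho=\psi\rho_J$. This is a marked epimorphism which lifts $\pi$ and has the counting function $m$.

Under $\psi$, the errors go to $\sum e_j^3\varepsilon_j=0$. Each of the four chosen copies of $\nu$ goes to $-\varepsilon/4$, and the other copies go to $0$. So the state of $\rho$ is $(m,z)$. We have lowered the level by the factor $p^{2+2J}$, which gives a computable $R$. \eop

\section{Decidability and elementary equivalence}

{\em Proof of Theorem \ref{main1}.} Let the sentence be in prenex form, with variables $x_1,\dots,x_r$ of sorts $k_1,\dots,k_r$. Let $\psi_i(x_1,\dots,x_i)$ be the formula which remains after removing the first $i$ quantifiers. Put
$$k=2k_1\cdots k_r,\qquad n=(k!)^2,\qquad M_i=n^{1+(r-i)R(k)},\qquad N=M_0.$$
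For bad $v$, let $T_v$ be the Galois group of the compositum of all Galois extensions of $K_v$ of degree at most $k|U|$. Then any system of markings, almost all standard, makes every epimorphism onto a $U$-group of order at most $k|U|$ a marked one.

A state of a given $U$-group and level is a tuple of natural numbers together with an element of a finite set. So it makes sense to say that a set of states is definable in Presburger arithmetic. Condition (\ref{state}) is a system of congruences. Pushforward and restriction of the level are definable as well.

\begin{claim}\label{translate}
Let $A$ be a solvable $U$-group of order at most $k_1\cdots k_i|U|$, and let $\bar c$ be an $i$-tuple from $S(A)$ of the appropriate sorts. From the groups $T$ and the maps $\theta$, one can compute a Presburger definable set $\mathcal S$ of states of $A$ of level $M_i$ with the following property: for every marked epimorphism $\pi\colon G\to A$, the formula $\psi_i(\pi^{-1}\bar c)$ holds in $S(G^{\sol})$ if and only if the state of $\pi$ belongs to $\mathcal S$.
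\end{claim}
{\em Proof.} We use downward induction on $i$. For $i=r$ the formula is quantifier-free, so its truth depends only on $A$ and $\bar c$. For the inductive step, passing to complements, we can assume that $\psi_i=\exists x_{i+1}\psi_{i+1}$.

A witness $gH$ belongs to the complete system of $G/(H\cap\ker\pi)$. So $\psi_i(\pi^{-1}\bar c)$ holds if and only if there are the following:
\begin{itemize}
\item an epimorphism $\alpha\colon B\to A$ with solvable kernel of order at most $k_{i+1}$;
\item an element $c\in S(B)$ of sort $k_{i+1}$;
\item an epimorphism $\rho\colon G\to B$ lifting $\pi$ such that $\psi_{i+1}(\pi^{-1}\bar c,\rho^{-1}c)$ holds.
\end{itemize}
There are finitely many triples $(B,\alpha,c)$ up to isomorphism. For each of them, the induction hypothesis gives a set $\mathcal S'$ of states of $B$.

Let $\mathcal S$ consist of the pushforwards of those states of level $M_i$ of the groups $B$ whose restrictions belong to the corresponding $\mathcal S'$. If $\rho$ exists, we give it the markings of $\pi$, and its state shows that the state of $\pi$ is in $\mathcal S$. The converse is Theorem \ref{lift}. \eop

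We apply Claim \ref{translate} with $i=0$ to the cyclotomic epimorphism $\pi_0\colon G\to U$. Presburger arithmetic is decidable, so it remains to compute the local data and the state of $\pi_0$ for one system of markings.

Finite Galois groups over $K$ and their decomposition and inertia groups are computable. By Krasner's lemma, so are the finitely many extensions of $K_v$ of bounded degree. The local invariant of an explicit cocycle is computable too. For instance, the Brauer equivalence of its crossed product with a given cyclic algebra is a sentence about $K_v$ with algebraic parameters, and the theories of $p$-adic and real fields are decidable \cite{PR}. This gives the groups $T$ and the maps $\theta$.

For each $c\in Z^3(U,\mu_N)$, find by search a cochain $\beta_c$ with $d\beta_c=\pi_0^*c$. At good places we use standard markings. Only finitely many of them contribute, and the contribution of $v$ is $\inv_v(\beta_c-\beta')$, where $\beta'$ is an unramified cochain on $G_v$ with $d\beta'=\pi_0^*c$. At a bad place, consider the finite group generated by $h_v^*C^2(T_v,\mu_N)$ and the restrictions of the $\beta_c$. Choose on it any homomorphism to $\Q/\Z$ compatible with $\theta$ and $\inv_v$. It extends to some $\varphi_v$, and it determines the contribution of $v$. \eop

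\noindent
{\em Proof of Theorem \ref{main2}.} Fix a sentence. By Claim \ref{translate}, it is enough to show that $U$, the local data and the state of $\pi_0$ can be chosen to be the same for $K$ and $K'$. In both cases $U=\Gal(F(\mu_{nN})/F)$.

By assumption, there is a bijection $w\mapsto w'$ between the bad places such that $G_{w'}=gG_wg^{-1}$ for some $g\in G_F$ depending on $w$. Multiplying $g$ on the left by an element of $G_{K'}$, we can assume that it fixes all roots of unity. We transport $T_w$, $\theta$ and the marking from $w$ to $w'$ by $g$. At good places we use standard markings. Then the counting functions agree.

For $c\in Z^3(U,\mu_N)$, choose $\beta$ with $d\beta=c$ on all of $G_F$. By (\ref{prism}), $w$ and $w'$ contribute equally to the value at $c$. Let $v$ be a good place of $F$, and let $\beta'$ be an unramified cochain at $v$ with $d\beta'=c$. The places of $K$ above $v$ contribute $[K:F]\inv_v(\beta-\beta')$ in total, and so do those of $K'$. So the states agree.

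We now construct an example. Let $\Omega/\Q$ be Galois with group $S_{27}$. By Hilbert's irreducibility theorem and Krasner's lemma, there is a field $F_1$ of degree $d=27!$ whose Galois closure has group $S_d$ and is linearly disjoint from $\Omega$, and such that at each prime ramified in $\Omega$, every completion of $F_1$ contains the completion of $\Omega$. Let $F$ be the compositum of $F_1$ and the quadratic subfield of $\Omega$. Then $\Gal(\Omega F/F)=A_{27}$, and all its decomposition groups are cyclic.

Let $H$ and $H'$ be the two groups of order $27$ and exponent $3$, embedded in $A_{27}$ by their regular representations. Let $K$ and $K'$ be their fixed fields. All non-trivial elements of $H$ and $H'$ lie in one conjugacy class of $A_{27}$. So $A_{27}/H$ and $A_{27}/H'$ are isomorphic as $C$-sets for every cyclic subgroup $C$, which gives the local isomorphisms. As $A_{27}$ is perfect, $K$ and $K'$ are linearly disjoint from $F(\mu_\infty)$. Finally, $K\not\cong K'$, because $H\times S_{d-1}$ and $H'\times S_{d-1}$ are not conjugate in $S_{27}\times S_d$. \eop

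\noindent
{\em Proof of Theorem \ref{main3}.} Choose $n$ divisible by $|\Gamma|$ and such that all $v\in S_0$ are bad. Put $N=n^{1+R(|\Gamma|)}$, and choose $T_v$ so that $\psi_v$ factors through it. Let $B=\Gamma\times U$, with the projection $\alpha\colon B\to U$ and the inclusion $\iota\colon U\to B$. Mark the cyclotomic epimorphism $\pi_0$, and let $f_v$ be its types.

For $v\in S_0$, put $f'_v=(\psi_v,f_v)$. The functional
$$b\mapsto\sum_{v\in S_0}\theta\bigl((f'_v)^*b-(\iota f_v)^*b\bigr)$$
on $C^2(B,\mu_N)$ kills cocycles, by the hypothesis applied to $b-\alpha^*\iota^*b$. So it is of the form $z_1\circ d$. Replacing $z_1$ by $z_1-\iota_*\alpha_*z_1$, we can assume that $\alpha_*z_1=0$.

Let $m$ count the types $f'_v$ for $v\in S_0$, the types $\iota f_v$ at the other bad places, and nothing else. Then $(m,\iota_*z_{\pi_0}+z_1)$ is a state of $B$ whose pushforward is the state of $\pi_0$. Apply Theorem \ref{lift} and project to $\Gamma$. At good places the types of the resulting epimorphism are not counted, so their images are cyclic. \eop

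\section{Final comments}

In Theorem \ref{lift} the group $A$ is arbitrary; only the kernel has to be solvable. So the only missing ingredient for $G_K$ itself is the following.

\begin{question}
Does Theorem \ref{lift} hold for kernels which are powers of a non-abelian finite simple group?
\end{question}

By the arguments of Section 5, a positive answer would show that $S(G_K)$ is decidable and that its theory does not determine $K$. It would also solve the inverse Galois problem over all number fields.

Theorem \ref{main2} gives only a sufficient condition for elementary equivalence. Its linear disjointness assumption was used to identify the cyclotomic quotients and to compare the functionals $z$ on them.

\begin{question}
Is $S(G_K^{\sol})\equiv S(G_{K'}^{\sol})$ whenever $K$ and $K'$ have isomorphic adele rings?
\end{question}

\end{document}
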